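\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,times}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\de}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\spec}{\operatorname{sp}}
\newcommand{\pf}{\noindent\emph{Proof}. }
\newcommand{\epf}{\hfill$\Box$\par\smallskip}

\begin{document}
\title{Wave breaking and compactness for integrable\\ systems of hydrodynamic type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the commuting flows of a semisimple $F$-manifold with compatible connection govern the global behaviour of its systems of hydrodynamic type. A periodic solution can escape breaking, and a sequence of solutions can keep oscillating, only if the system is a linear combination of $n$ explicit period flows. No convexity is assumed, and a generic flow of every hierarchy is not such a combination. For the nonlinear string with an analytic stress law, every non-constant periodic solution breaks. For polynomial laws with any number of inflection points, vanishing viscosity yields global weak solutions for all periodic data of finite energy. Breaking and compactness can both fail for a smooth law with three inflection points.
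\end{abstract}

\section{Introduction}

Since the work of Dubrovin, Novikov and Tsarev \cite{dn,ts}, a diagonal system
\beq\label{sys}
r^i_t=v^i(r)\,r^i_x,\qquad i=1,\dots,n,
\eeq
is called integrable, or semi-Hamiltonian, when it belongs to a family of commuting flows depending on $n$ functions of one variable. Lorenzoni, Pedroni and Raimondo \cite{lpr} identified these families with the hierarchies $r_t=X\circ r_x$ of semisimple $F$-manifolds with compatible connection. The identification has since been carried beyond the semisimple case, together with the generalized hodograph method \cite{lpg,al}. All these results are local. They leave open two global questions: does a periodic solution break, and can a sequence of solutions sustain oscillations?

The known answers depend on the derivatives $\de_iv^i$. If these never vanish (genuine nonlinearity), periodic waves break by an argument of Lax, and oscillations are excluded by compensated compactness \cite{lax,ta,dp,se86,se}. If they vanish identically (linear degeneracy), smooth solutions are global and oscillations propagate \cite{se}. The intermediate case is the typical one, and it is where the global study of particular integrable systems has stopped; see for instance \cite{bm}. The difficulty is already present for the nonlinear string
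\beq\label{string}
u_t=p_x,\qquad p_t=\sigma(u)_x,\qquad \sigma'>0 .
\eeq
When $\sigma''$ changes sign, breaking of periodic waves is known for small data \cite{km,lk}. DiPerna's compactness theorem \cite{dp} and its finite energy versions \cite{lin,sh} allow one inflection point. To our knowledge, the later refinements \cite{gr,cll} also restrict the sign changes of $\sigma''$.

In this paper we replace conditions on $\de_iv^i$ by a linear condition inside the hierarchy. After some preparation in Section 2, we attach in Section 3 to each probability measure $n$ commuting flows $U_1,\dots,U_n$, its \emph{period flows}. We call $X$ \emph{resonant} with the measure if
$$X=\omega_1U_1+\dots+\omega_nU_n$$
for some constants $\omega_j$. Sections 4 and 5 contain the following results.

1. A periodic solution, of any size, breaks unless $X$ is resonant with the distribution of its initial values. For small data the converse holds, and a solution which does not break is quasi-periodic (Theorems \ref{break} and \ref{quasi}).

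2. A sequence of solutions can oscillate only if $X$ is resonant with its Young measure. In every hierarchy a generic flow is resonant with no measure (Theorems \ref{young} and \ref{generic}).

In Section 6 we treat the string, with no bound on the number of inflection points.

3. If $\sigma$ is real analytic on $\R$ and not affine, and $\sqrt{\sigma'}$ is integrable at neither end, then all non-constant periodic solutions break and DiPerna's theorem holds (Theorem \ref{analytic}). Both conclusions fail for an explicit law which is analytic on a half-line (Theorem \ref{example}).

4. If $\sigma$ is any polynomial with $\sigma'>0$, then for all periodic data of finite energy the viscous approximations converge, along a subsequence, to a global weak solution (Theorem \ref{poly}). Uniqueness is not addressed.

The conservation laws supported in a half-space, and the constants $\omega_j$ which they produce from a Young measure, are due to Serre \cite{se86,se}; for unbounded measures, half-plane laws were used by Shearer \cite{sh}. Our proofs depart from theirs at the next step. We do not look for a sign, and we read the resulting relations as a boundary value problem for the symmetries. For the string this problem says that a linear wave crosses an inhomogeneous medium without reflection.

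\section{Symmetries and conservation laws}

Let $M=I_1\times\dots\times I_n$ be a compact box in the canonical coordinates of an $F$-manifold with compatible connection. All data are smooth up to the boundary, and all sums are written explicitly. By \cite[Section 5]{lpr}, the hierarchy consists of the systems (\ref{sys}) for which $X=\sum v^i\de_i$ solves
\beq\label{flow}
\de_kv^i=\Gamma^i_{ki}(v^k-v^i),\qquad i\ne k .
\eeq
We call these vector fields \emph{flows}; the $v^i$ need not be distinct. The curvature condition of \cite{lpr} means that $\Gamma^i_{ki}=\de_k\log H_i$ for some functions $H_i>0$, whose rotation coefficients $\beta_{ki}=\de_kH_i/H_k$ satisfy
\beq\label{darboux}
\de_l\beta_{jk}=\beta_{jl}\beta_{lk}\qquad(j,k,l\ \mbox{distinct}).
\eeq
Nothing else will be used. Every strictly hyperbolic semi-Hamiltonian system provides such data \cite{ts}, and so does every strictly hyperbolic diagonal system with $n=2$.

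With $w_k=H_kv^k$, equation (\ref{flow}) becomes the first of the two systems
\begin{eqnarray}
\de_jw_k&=&\beta_{jk}w_j,\qquad j\ne k,\label{sym}\\
\de_j\psi_k&=&\beta_{kj}\psi_j,\qquad j\ne k.\label{adj}
\end{eqnarray}
For any two solutions the form $\sum\psi_kw_k\,dr^k$ is closed. Hence each $\psi$ defines, up to constants, a \emph{conservation law} $\e=(\eta,q)$ by
$$d\eta=\sum\psi_kH_k\,dr^k,\qquad dq=\sum\psi_kH_kv^k\,dr^k .$$
Solutions of (\ref{sys}) satisfy $\eta_t=q_x$, and the density $\eta$ does not depend on the flow.

We shall use Darboux's theorem \cite{da,ts}. Under (\ref{darboux}), system (\ref{sym}) has exactly one solution whose $k$-th component is a prescribed smooth function on the $k$-th axis through a given point. This solution is obtained by successive approximations, and depends smoothly on the point and on parameters. The same applies to (\ref{adj}).

Fix $a\in M$. For $\xi\in I_j$, let $R^j(r;\xi)$ be the solution of (\ref{sym}) with data $R^j_j=0$ and $R^j_k=\beta_{jk}$, $k\neq j$, on the axes through the point obtained from $a$ by replacing $a_j$ with $\xi$.

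\begin{prop}\label{rep}
The solution of (\ref{sym}) with data $f_k$ on the axes through $a$ is
$$w_k(r)=f_k(r^k)+\sum_j\int_{a_j}^{r^j}R^j_k(r;\xi)f_j(\xi)\,d\xi .$$
The same formula, with another smooth kernel, holds for (\ref{adj}).
\end{prop}

\pf By (\ref{darboux}), the functions $(\beta_{jk})_{k\ne j}$ solve (\ref{sym}) in the variables other than $r^j$. So $R^j_k=\beta_{jk}$ on the whole hyperplane $r^j=\xi$. Differentiating the upper limit of the $j$-th integral therefore gives $\beta_{jk}f_j(r^j)$, and differentiating under the integral signs gives the rest of $\beta_{jk}w_j$. The data are the prescribed ones because $R^k_k=0$ on the $k$-th axis through $a$. \epf

\section{Period flows}

Let $\mu$ be a probability measure on $M$ which is not a point mass. We write $\av{\cdot}$ for its averages, and $B=\prod[a_k,b_k]$ for the smallest box containing its support. If $a_k=b_k$, we freeze $r^k$ and delete it from the list of variables. The remaining coefficients still satisfy (\ref{darboux}), and solutions of the smaller systems extend to $M$ by taking zero data on the deleted axes. We may thus assume $a_k<b_k$ for all $k$. Let $E_k$ be the edge of $B$ through $a=(a_1,\dots,a_n)$ in the $k$-th direction.

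For a smooth function $f$ on $I_j$, let $\e^-_j[f]$ be the conservation law which vanishes at $a$ and has data $\psi_j=f$, $\psi_k=0$ $(k\ne j)$ on the axes through $a$. Define $\e^+_j[f]$ in the same way from the other endpoint of $E_j$. By Proposition \ref{rep}, the components $\psi_k$, $k\ne j$, vanish on the face $r^j=a_j$ in the first case and on the face $r^j=b_j$ in the second. Hence so does the conservation law, and
\beq\label{L1}
\sup_B|\e_j^\pm[f]|\le C\|f\|_{L^1(E_j)} .
\eeq
Consequently there are functions $\phi_j$, bounded by a constant depending only on $M$ and $H$, such that the density of $\e^-_j[f]$ satisfies
\beq\label{phi}
\av{\eta}=\int_{a_j}^{b_j}f\phi_j\,d\xi .
\eeq
They define smooth solutions of (\ref{sym}),
$$W^j(r)=-\int_{a_j}^{b_j}R^j(r;\xi)\phi_j(\xi)\,d\xi .$$

\begin{defi}
Let $V^j$ be the solution of (\ref{sym}) with data
$$V^j_k=W^j_k\quad(k\ne j),\qquad V^j_j=H_j-\sum_{k\ne j}W^k_j$$
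on the axes through $a$. The \emph{period flows} of $\mu$ are $U_j=\sum_k(V^j_k/H_k)\,\de_k$. A flow $X$ is \emph{resonant} with $\mu$ if $X=\sum\omega_jU_j$ on $B$ for some real constants $\omega_j$.
\end{defi}

By uniqueness, $\sum U_j$ is the unity $\sum\de_j$, and resonance is equivalent to
\beq\label{res}
H_i(v^i-\omega_i)=\sum_{j\ne i}(\omega_j-\omega_i)W^j_i\quad\mbox{on }E_i,\qquad i=1,\dots,n .
\eeq
If only one variable is left, this says that its velocity is constant on $B$.

\begin{prop}\label{key}
Suppose there are a probability measure $\mu'$ on $B$ and constants $\omega_j$ such that $\int q\,d\mu'=\omega_j\av{\eta}$ for all the laws $\e^\pm_j[f]$ and all $j$. Then $X$ is resonant with $\mu$.
\end{prop}

\pf Let $\psi$ correspond to $\e=\e_i^+[f]$. On $B$ we have
$$\e=\e(a)+\sum_j\e^-_j[\psi_j|_{E_j}],\qquad \e(a)=-\int_{E_i}fH_i\,(1,v^i)\,dr^i .$$
Applying the functional $\int q\,d\mu'-\omega_i\av{\eta}$ gives
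\beq\label{step}
\int_{E_i}fH_i(v^i-\omega_i)\,dr^i=\sum_{j\ne i}(\omega_j-\omega_i)\int_{E_j}\psi_j\phi_j\,dr^j .
\eeq
Now consider
\beq\label{Phi}
\Phi^j_k(r)=\delta_{jk}\phi_j(r^j)-\int_{r^j}^{b_j}R^j_k(r;\xi)\phi_j(\xi)\,d\xi .
\eeq
If $\phi_j$ is smooth, this is a solution of (\ref{sym}) by Proposition \ref{rep}. We integrate the closed form $\sum\psi_k\Phi^j_k\,dr^k$ around the rectangle spanned by $E_i$ and $E_j$. It vanishes on the side $r^i=b_i$, where $\psi_j=0$, and on the side $r^j=b_j$, where $\Phi^j_i=0$. Moreover $\Phi^j_j=\phi_j$ on $E_j$ and $\Phi^j_i=W^j_i$ on $E_i$. Hence
$$\int_{E_j}\psi_j\phi_j\,dr^j=\int_{E_i}fW^j_i\,dr^i ,$$
and by approximation this holds for every bounded $\phi_j$. Since $f$ is arbitrary, (\ref{step}) yields (\ref{res}). \epf

\section{The periodic Cauchy problem}

Let $r_0:\R/\mathbb{Z}\to M$ be a non-constant initial datum, and let $\mu$ be its distribution, that is, the image of $dx$. Constant components remain constant and are deleted as above.

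\begin{thm}\label{break}
If the $C^1$ solution of (\ref{sys}) with datum $r_0$ exists for all $t\ge0$, or for all $t\le0$, then $X$ is resonant with $\mu$.
\end{thm}

\pf By the symmetry $(x,t)\mapsto(-x,-t)$ it is enough to treat $t\ge0$. Each $r^j$ is constant along the curves $dx/dt=-v^j$, so the solution stays in $B$. Let $\gamma_j^-(t)$ and $\gamma_j^+(t)$ be such curves issuing from points of $[0,1)$ where $r_0^j=a_j$ and $r_0^j=b_j$. Curves of one family do not cross and are permuted by $x\mapsto x+1$, so $|\gamma_j^+-\gamma_j^-|<1$.

For $(\eta,q)=\e_j^\pm[f]$, the closed form $\eta\,dx+q\,dt$ vanishes along $\gamma_j^\pm$, and its period in $x$ is $\av{\eta}$. By Stokes' theorem,
$$\int_0^Tq(r(0,t))\,dt=-\gamma_j^\pm(T)\av{\eta}+O(1).$$
Choose $T_l\to\infty$ such that $-\gamma_j^\pm(T_l)/T_l\to\omega_j$ for every $j$, and such that the distributions of $r(0,\cdot)$ on $[0,T_l]$ converge weakly to a measure $\mu'$. Proposition \ref{key} then applies. \epf

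For small data resonance is also sufficient. We apply Tsarev's hodograph method \cite{ts}, with the feet of the characteristics as independent variables in place of the $r^i$.

\begin{thm}\label{quasi}
There is $\epsilon>0$, depending only on $M$ and $H$, with the following property. If $r_0$ is smooth, $|r_0'|\le\epsilon$ and $X=\sum\omega_jU_j$ on $B$, then the solution exists for all $t\in\R$ and has the form
$$r(x,t)=\mathcal{R}(x+\omega_1t,\dots,x+\omega_nt)$$
with $\mathcal{R}:\R^n/\mathbb{Z}^n\to B$ smooth.
\end{thm}

\pf Put $h_k=r_0^k$ and $h(y)=(h_1(y_1),\dots,h_n(y_n))$. Let $e_j$ be the standard basis of $\R^n$ and $\one=\sum e_j$. The pull-back of (\ref{sym}),
\beq\label{lift}
\de w_k/\de y_j=h_j'(y_j)\,\beta_{jk}(h(y))\,w_j,\qquad j\ne k,
\eeq
is again a system of Darboux type. As in Proposition \ref{rep}, its solution with data $\chi_k$ on the axes through $y^0$ is
\beq\label{liftrep}
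w_k(y)=\chi_k(y_k)+\sum_j\int_{y^0_j}^{y_j}R^j_k\big(h(y);h_j(\tau)\big)\chi_j(\tau)\,dh_j(\tau),
\eeq
the kernel being based at $h(y^0)$. For $y^0=0$, the condition $w(x\one)=xH(r_0(x))$ is a linear Volterra system for $\chi$. So it determines a unique solution $w$, and by uniqueness
\beq\label{shift}
w(y+\one)=w(y)+H(h(y)).
\eeq
We claim that
\beq\label{periods}
w(y+e_j)-w(y)=V^j(h(y)).
\eeq

To see this, write the same $w$ in the form (\ref{liftrep}) with a new base point $y^0$ such that $h(y^0)=a$. Let $\psi$ and $\eta$ correspond to $\e^-_j[f]$. The form $\alpha=\sum\psi_k(h)w_k\,dh_k$ is closed on $\R^n$, and by (\ref{shift}) the expression $\int_y^{y+\one}\alpha-\eta(h(y))$ does not depend on $y$. At $y=0$ we integrate along the diagonal and find $-\av{\eta}$. At $y=y^0$ we go first along the $j$-th axis and then inside the hyperplane $y_j=y_j^0+1$, where $\alpha$ vanishes. Comparing the results, we get
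$$\int_{y_j^0}^{y_j^0+1}f(h_j)\chi_j\,dh_j=-\int_{a_j}^{b_j}f\phi_j\,d\xi\qquad\mbox{for all }f.$$
On the $k$-th axis through $y^0$, formula (\ref{liftrep}) now gives $w_k(y+e_j)-w_k(y)=W^j_k(h(y))$ for $j\ne k$. Since $R^k_k=0$ on $E_k$, it also gives there
$$w_k(y+\one)-w_k(y)=w_k(y+e_k)-w_k(y)+\sum_{j\ne k}W^j_k(h(y)).$$
In view of (\ref{shift}), the two sides of (\ref{periods}) are solutions of (\ref{lift}) with the same data. This proves the claim.

The sides of $B$ are at most $\epsilon$, so $W^j=O(\epsilon)$ in $C^1$. Hence the matrix $U(y)$ with columns $U_j(h(y))$ is $I+O(\epsilon)$ in $C^1$. The Volterra system shows that $w_k/H_k=y_k+O(\epsilon)$ in $C^1([0,1]^n)$. Put
$$\Psi(y)=U(y)^{-1}(w_1/H_1,\dots,w_n/H_n)^T .$$
By (\ref{periods}), $\Psi(y)-y$ is $\mathbb{Z}^n$-periodic. It is also $O(\epsilon)$ in $C^1$, so $\Psi$ is a diffeomorphism of $\R^n$ for small $\epsilon$. Since $U\one=\one$, we have $\Psi(x\one)=x\one$.

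Set $y(x,t)=\Psi^{-1}(x\one+t\omega)$. By resonance, this point is a zero of the functions $G_k=w_k-xH_k-tH_kv^k$. For fixed $(x,t)$ they solve (\ref{lift}), so their Jacobian in $y$ is diagonal at a zero. Therefore
$$\frac{\de G_k}{\de y_k}\,dy_k=H_k\,(dx+v^k\,dt),$$
which implies $\de_ty_k=v^k\de_xy_k$. Thus $h(y(x,t))$ is the required solution, with $\mathcal{R}=h\circ\Psi^{-1}$. \epf

\section{Oscillations and generic flows}

We say that a flow has the \emph{compactness property} if the following holds. Any sequence of measurable $M$-valued functions of $(x,t)$, for which $\eta_t-q_x$ is precompact in $H^{-1}_{\rm loc}$ for every conservation law, is precompact in $L^1_{\rm loc}$. When the system has a strictly convex entropy, bounded sequences of entropy solutions and of viscous approximations are of this kind \cite{dp,se}.

Write $\e\wedge\tilde\e=\eta\tilde q-\tilde\eta q$. The div-curl lemma of Murat and Tartar \cite{ta} states that $\e\wedge\tilde\e$ passes to the limit, in the sense of distributions, when $\e$ and $\tilde\e$ converge weakly in $L^2_{\rm loc}$ and both satisfy the $H^{-1}$ condition above. It follows that, almost everywhere, the Young measure of a sequence as above satisfies Tartar's equation
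\beq\label{tartar}
\av{\e\wedge\tilde\e}=\av{\e}\wedge\av{\tilde\e}
\eeq
for all pairs of conservation laws. The sequence converges strongly if these measures are point masses.

\begin{thm}\label{young}
If $\mu$ satisfies (\ref{tartar}) and is not a point mass, then $X$ is resonant with $\mu$.
\end{thm}

\pf We first follow Serre \cite{se86}. Fix $j$. If $f=0$ on $[a_j,\xi']$, then $\e_j^-[f]=0$ for $r^j\le\xi'$. If $\tilde f=0$ on $[\xi,b_j]$, then $\e_j^+[\tilde f]=0$ for $r^j\ge\xi$. For $\xi<\xi'$ the supports are disjoint, so by (\ref{tartar}) the two averages are parallel.

Take $\xi'$ close to $b_j$, with $f$ positive and increasing to the right of $\xi'$. By Proposition \ref{rep}, $\psi_j\ge f(r^j)\big(1-C(b_j-\xi')\big)$ on $B$, so $\eta>0$ for $r^j>\xi'$. Since $B$ is minimal, $\av{\eta}\neq0$. In the same way we get laws with $\av{\eta}\ne0$ supported arbitrarily close to the face $r^j=a_j$. The averages of all these special laws are parallel to one vector $(1,\omega_j)$.

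If $f$ vanishes near the endpoints of $E_j$, each of $\e_j^\pm[f]$ can be paired with a special law of disjoint support. So it satisfies $\av{q}=\omega_j\av{\eta}$. By (\ref{L1}) this extends to all $f$, and Proposition \ref{key} applies with $\mu'=\mu$. \epf

The flows form a Fr\'echet space with the topology of $C^\infty(M)$.

\begin{thm}\label{generic}
For every $F$-manifold as above, the flows which are resonant with some measure form a meagre set. Every other flow has the compactness property, and all its non-constant periodic $C^1$ solutions break in both directions of time.
\end{thm}

\pf The second assertion follows from Theorems \ref{break} and \ref{young}. For the first, note that $|\de_i^m(W^j_i/H_i)|\le A_m$, with constants $A_m$ independent of $\mu$ and of the flow. Let $\mathcal{Y}_N$ be the set of flows such that, for some $i$ and on some segment of length $1/N$ in the $i$-th direction,
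$$|\de_i^mv^i|\le NA_m\qquad\mbox{for all }m\ge1 .$$
By (\ref{res}), every resonant flow lies in some $\mathcal{Y}_N$. These sets are closed, because the segments form a compact family.

Fix $m\geq1$, and let $Y_\lambda$ be the flow given by Proposition \ref{rep} with $f_k(\xi)=\lambda^{1/2-m}\sin\lambda\xi$ for all $k$. As $\lambda\to\infty$, $Y_\lambda\to0$ in $C^{m-1}$, while $\de_i^mY_\lambda^i=f_i^{(m)}/H_i+o(1)$ has supremum of order $\lambda^{1/2}$ on every segment of length $1/N$ in the $i$-th direction. So for any $X$, the flow $X+Y_\lambda$ is eventually outside $\mathcal{Y}_N$. Hence $\mathcal{Y}_N$ has empty interior. \epf

\begin{rmk}
The exceptional set is needed. If $r$ is a solution given by Theorem \ref{quasi}, the functions $r(lx,lt)$ satisfy all conservation laws exactly, and no subsequence converges strongly as $l\to\infty$.
\end{rmk}

\section{An example: the nonlinear string}

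For system (\ref{string}) put
$$c=\sqrt{\sigma'},\qquad z=\int_0^uc\,du,\qquad r=\frac{z+p}2,\qquad s=\frac{z-p}2 .$$
We regard $c$ as a function of $z=r+s$. The system becomes $r_t=cr_x$, $s_t=-cs_x$, with $H_1=H_2=c^{-1/2}$ and
$$\beta_{12}=\beta_{21}=\beta(z)=-\frac{1}{2c}\frac{dc}{dz}.$$
The equations (\ref{sym}) read
\beq\label{dirac}
(\de_z-\de_p)g_1=\beta g_2,\qquad(\de_z+\de_p)g_2=\beta g_1 .
\eeq
Since the flow and the connection are now tied together, Theorem \ref{generic} does not apply.

\subsection{Analytic stress laws}

We need a variant of Borg's theorem on reflectionless Dirac operators (compare \cite{cg}), which has a short direct proof.

\begin{prop}\label{pulse}
Let $\beta$ be smooth and real on $\R$. If (\ref{dirac}) has a non-zero smooth real solution on $\R^2$ supported in a strip $|z-p|\le L$, then $\beta=0$.
\end{prop}

\pf Since $\de_p|g|^2=\de_z(g_1^2-g_2^2)$, the energy $\int|g|^2dz$ does not depend on $p$. The transform $G(z,\kappa)=\int e^{-i\kappa p}g\,dp$ is entire in $\kappa$ and solves
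\beq\label{ode}
G_1'=i\kappa G_1+\beta G_2,\qquad G_2'=-i\kappa G_2+\beta G_1 .
\eeq
In particular $G(z,\cdot)\not\equiv0$ for each $z$, and
$$(|G_2|^2-|G_1|^2)'=2\im\kappa\,|G|^2 .$$
By the support condition and conservation of energy, $G(\cdot,\kappa)$ is square integrable at $-\infty$ when $\im\kappa>0$, and at $+\infty$ when $\im\kappa<0$. In both cases the last identity gives $|G_1|\le|G_2|$. By Liouville's theorem, $G_1/G_2=\nu(z)$ does not depend on $\kappa$. But (\ref{ode}) gives $\nu'=2i\kappa\nu+\beta(1-\nu^2)$, so $\nu=0$ and $\beta=0$. \epf

\begin{thm}\label{analytic}
Let $\sigma$ be real analytic on $\R$ and not affine, with $\sigma'>0$, and suppose that $z$ ranges over all of $\R$. Then the string is resonant with no measure. Hence every non-constant periodic $C^1$ solution breaks in both directions of time, and the compactness property holds on every compact box.
\end{thm}

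\pf Suppose that there is a resonance. If one variable is frozen, then $c$ is constant on an interval and $\sigma$ is affine. Otherwise (\ref{res}) gives
\beq\label{edge}
w^0_1(r,a_2)=(\omega_2-\omega_1)W^2_1(r,a_2),\qquad a_1\le r\le b_1,
\eeq
where $w^0=c^{-1/2}(c-\omega_1,-c-\omega_1)$ is a nowhere vanishing solution of (\ref{dirac}) depending only on $z$.

The kernel $R^2$ is defined on the whole plane. It is analytic in $r$, locally uniformly in $\xi$, because the successive approximations converge in a complex neighbourhood of any compact set. So (\ref{edge}) holds for all real $r$.

With $\Phi^2$ as in (\ref{Phi}), define $w$ to be $w^0$ for $s<a_2$, to be $(\omega_2-\omega_1)\Phi^2$ for $a_2\le s\le b_2$, and to be $0$ for $s>b_2$. The component $w_1$ is continuous across both lines, and the equations differentiate $w_2$ only along them. Thus $w$ is a locally bounded weak solution of (\ref{dirac}) on $\R^2$.

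Take $\varphi\in C_c^\infty(\R)$ with integral one, and let $g$ be the convolution of $w$ with $\varphi'$ in the variable $p$. It solves (\ref{dirac}) and is smooth in $p$, hence smooth. It is supported in a strip $|z-p|\le L$, and $\int g\,dp=w^0(z)\ne0$. Proposition \ref{pulse} gives $\beta=0$, so $\sigma$ is affine. \epf

\subsection{Vibrations which do not break}

Time-periodic solutions for a specially designed law were found by Greenberg and Rascle \cite{grr}. The following explicit example shows that analyticity on the whole line cannot be dropped from Theorem \ref{analytic}. It comes from a binary Darboux transformation, and $\beta$ is of the type known as a positon \cite{ma}.

\begin{thm}\label{example}
Let $\sigma$ be the analytic law on $u>0$ defined by
$$c(z)=\left(\frac{z+\sin z}{z-\sin z}\right)^2,\qquad u=\int_0^z\frac{dz}{c},\qquad d\sigma=c\,dz,\qquad z>0 .$$
Then (\ref{string}) has a non-constant real analytic solution, periodic in $x$ and in $t$. The same solution solves (\ref{string}) for a law $\sigma\in C^\infty(\R)$ with $\inf\sigma'>0$ such that $\sigma''$ has exactly three zeros. For both laws the compactness property fails.
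\end{thm}

\pf Put $Y_1=(\cos r,\sin r)^T$, $Y_2=(\cos s,-\sin s)^T$ and
$$\Omega=\tfrac12(zI+\sin z\,S),\qquad S=\begin{pmatrix}\cos p&\sin p\\ \sin p&-\cos p\end{pmatrix}.$$
Then $\de_r\Omega=Y_1Y_1^T$ and $\de_s\Omega=Y_2Y_2^T$. Since $S^2=I$ and $SY_2=Y_1$,
$$Y_1^T\Omega^{-1}Y_2=\frac{2(z\cos z-\sin z)}{z^2-\sin^2z}=-\beta .$$
Let $j_0=2.40\dots$ be the first positive zero of the Bessel function $J_0$, and substitute
$$r=z_0/2+j_0\cos y_1,\qquad s=z_0/2+j_0\cos y_2 .$$
The vector $\Theta=\int_0^{y_1}Y_1\,dy_1+\int_0^{y_2}Y_2\,dy_2$ is $2\pi$-periodic in both variables, because $\int_0^{2\pi}e^{ij_0\cos y}dy=0$. Writing $\dot r=dr/dy_1$ and $\dot s=ds/dy_2$, set
$$P=1-\dot r\,Y_1^T\Omega^{-1}\Theta,\qquad Q=1-\dot s\,Y_2^T\Omega^{-1}\Theta .$$
Differentiation gives $\de P/\de y_2=\beta\dot rQ$ and $\de Q/\de y_1=\beta\dot sP$. These relations say that the forms
$$dx=c^{1/2}(P\,dy_1-Q\,dy_2),\qquad dt=c^{-1/2}(P\,dy_1+Q\,dy_2)$$
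are closed.

For large $z_0$ we have $\Omega^{-1}=O(1/z_0)$, so $P,Q>0$ and $y\mapsto(x,t)$ is a local diffeomorphism. Exchanging $y_1$ and $y_2$ exchanges $P$ and $Q$. Hence the two periods of this map are $(x_0,t_0)$ and $(-x_0,t_0)$, with $x_0,t_0>0$. The induced covering of tori is an isomorphism on fundamental groups, so the map is a diffeomorphism of $\R^2$. The function $r$ is constant along $dx=-c\,dt$, and $s$ along $dx=c\,dt$. We have therefore a solution, with periods $2x_0$ in $x$ and $2t_0$ in $t$. Its rescalings violate the compactness property.

The zeros of $\beta$ are simple and asymptotic to the points $(l+\frac12)\pi$. Take $z_0=(l+\frac12)\pi$ with $l$ large. Since $\pi<2j_0<2\pi$, the range $|z-z_0|\le2j_0$ of the solution contains exactly three zeros, all interior. Outside this range we extend $c$ smoothly, with non-zero derivative and positive finite limits. \epf

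\subsection{Polynomial stress laws and vanishing viscosity}

Let now $\sigma$ be a polynomial of degree $d\ge3$ with $\sigma'>0$. We may assume $\sigma(0)=0$, and we put $\Sigma(u)=\int_0^u\sigma$. For the viscous approximations we have only the energy estimate, so we must solve Tartar's equation for measures with unbounded support. Scattering theory will take the place of the box $B$.

A solution $g$ of (\ref{dirac}) gives a conservation law
\beq\label{law}
\eta=c^{-1/2}(g_1-g_2),\qquad q=c^{1/2}(g_1+g_2),
\eeq
and for two such laws $\e\wedge\tilde\e=2\det(g,\tilde g)$. We call \emph{harmonic} the laws with $g=e^{i\kappa p}G(z)$, where $\kappa\ne0$ is real and $G$ solves (\ref{ode}). For $G=e^{i\kappa z}m$, system (\ref{ode}) becomes
\beq\label{meq}
m_1'=\beta m_2,\qquad m_2'=-2i\kappa m_2+\beta m_1 .
\eeq
Let $\Pi^\pm=\{\kappa\ne0:\pm\im\kappa\ge0\}$.

\begin{prop}\label{jost}
For $\kappa\in\Pi^\pm$, system (\ref{meq}) has a solution $m^\pm$ tending to $(1,0)$ as $z\to\pm\infty$. It is continuous in $\kappa$, holomorphic in the interior of $\Pi^\pm$, and
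\beq\label{mbound}
|m^\pm(z,\kappa)|\le C(1+|\kappa|^{-N})\qquad\mbox{for all real }z,
\eeq
with an even integer $N$. Put $F^\pm=e^{i\kappa z}m^\pm$, and let $\tilde F^\pm(z,\kappa)$ be $F^\pm(z,-\kappa)$ with its components exchanged. For real $\kappa\neq0$ we have $\det(F^+,\tilde F^+)=1$ and
\beq\label{scatter}
F^-=\tau(\kappa)F^++\rho(\kappa)\tilde F^+,
\eeq
where:

\noindent 1. $1/\tau$ extends to a bounded holomorphic function in the lower half-plane;

\noindent 2. $|\rho/\tau|\le Ce^{-\delta|\kappa|}$ for some $\delta>0$;

\noindent 3. $\rho$ does not vanish identically in any punctured neighbourhood of $0$.
\end{prop}

\pf We have $\beta=-\sigma''/(4c^3)$, and $1+|z|$ is comparable to $(1+|u|)^{(d+1)/2}$. On a disc around a real $u$ whose radius is a small multiple of $1+|u|$, the function $c$ is holomorphic and its ratio to $c(u)$ is close to $1$. The image of this disc under $z$ thus contains a disc of radius comparable to $1+|z|$. By Cauchy's estimate, $\beta$ is holomorphic in a strip $|\im z|\le\delta$, where
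$$|\beta|\le C(1+|z|)^{-1},\qquad|\beta'|\le C(1+|z|)^{-2}.$$

Put $\vartheta=\beta/(2i\kappa)$, and choose $K$ so that $|\vartheta|\le1/2$ when $(1+|z|)|\kappa|\ge K$. In this region the substitution $m=(\tilde m_1-\vartheta\tilde m_2,\ \tilde m_2+\vartheta\tilde m_1)$ turns (\ref{meq}) into
$$\tilde m'={\rm diag}(0,-2i\kappa)\,\tilde m+O\big(|\kappa|^{-1}(1+|z|)^{-2}\big)\tilde m .$$
The integral of the remainder over the region is bounded uniformly in $\kappa$. The diagonal part does not increase norms as $z$ decreases if $\kappa\in\Pi^+$, or as $z$ increases if $\kappa\in\Pi^-$. So the Volterra series starting from $\pm\infty$ converges to $m^\pm$, and the growth in the region is bounded. The remaining interval has length $O(1/|\kappa|)$, and there Gronwall's inequality gives a factor $C|\kappa|^{-N}$. This proves (\ref{mbound}). The determinant of $F^+$ and $\tilde F^+$ is constant, and is computed at $+\infty$.

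From $(|m_1|^2-|m_2|^2)'=-4\im\kappa\,|m_2|^2$ we get
\beq\label{cone}
|m_1^\pm|^2-|m_2^\pm|^2\ge1\qquad\mbox{on }\Pi^\pm,
\eeq
with equality for real $\kappa$. The function $\tau=\det(F^-,\tilde F^+)$ is holomorphic in the lower half-plane and equals $\lim_{z\to+\infty}m_1^-$. So $|\tau|\ge1$, which proves 1. For real $\kappa$ we also get $|\tau|^2-|\rho|^2=1$.

For real $\kappa$ the solutions $m^\pm$ extend holomorphically to the strip. They tend to $(1,0)$ along each horizontal line, because $\beta\to0$ uniformly. So (\ref{mbound}) holds on these lines by the same proof. Evaluating the constant $\rho=e^{2i\kappa z}\det(m^+,m^-)$ at $z=i\delta\,{\rm sign}\,\kappa$ proves 2 for $|\kappa|\geq1$. For $|\kappa|\le1$ we use $|\rho|\le|\tau|$.

Suppose that $\rho=0$ for $0<|\kappa|<\kappa_0$. Then the ratios $m_2^\pm/m_1^\pm$ agree there. By (\ref{cone}) they have modulus less than one, so for each $z$ they join into a holomorphic function $\nu(z,\kappa)$ on the disc $|\kappa|<\kappa_0$, with $|\nu|<1$. As $z\to+\infty$ it tends to zero on the upper half-disc, hence also at $\kappa=0$ by Vitali's theorem. But at $\kappa=0$ we have $\nu'=\beta(1-\nu^2)$. Thus $(1+\nu)/(1-\nu)$ is a constant multiple of $1/c$, which tends to zero, and $\nu\to-1$. This contradiction proves 3. \epf

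In particular, $G$ is bounded for every harmonic law.

\begin{prop}\label{dirac-mass}
Let $\mu$ be a probability measure on $\R^2$ with $\av{p^2+\Sigma(u)}<\infty$. Suppose that (\ref{tartar}) holds whenever $\e$ is harmonic and $\tilde\e$ is harmonic or equal to $(u,p)$. Then $\mu$ is a point mass.
\end{prop}

\pf Write a polynomially bounded function of $\kappa\in\R$ as $A=\int e^{2i\kappa\xi}\check A(\xi)\,d\xi$, with $\check A$ a tempered distribution, and let $\spec A$ be the support of $\check A$. By the Paley--Wiener theorem, $\spec A\subset[\alpha,\infty)$ if and only if $e^{-2i\kappa\alpha}A$ extends holomorphically to the upper half-plane with polynomial growth. The same holds for $(-\infty,\alpha]$ and the lower half-plane. Hence one-sided bounds on spectra add under multiplication.

Let $\mathbf{a}^\pm_\kappa$ and $\mathbf{b}^\pm_\kappa$ be the harmonic laws with $G=\kappa^NF^\pm$ and $G=\kappa^N\tilde F^\pm$. Their averages $A^\pm(\kappa)$ and $B^\pm(\kappa)$ are polynomially bounded by (\ref{mbound}). Tartar's equation gives
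\beq\label{dets}
A^+\wedge B^+=2\kappa^{2N}\av{e^{2i\kappa p}},\qquad A^-\wedge B^+=2\kappa^{2N}\tau\,\av{e^{2i\kappa p}} .
\eeq
In particular $A^\pm\not\equiv0$. Put $\alpha=\inf\spec A^+$ and $\alpha'=\sup\spec A^-$. We claim that
\beq\label{order}
\alpha'\le\alpha .
\eeq

The law $\mathbf{a}^\pm_\kappa$ comes from $g=\kappa^Ne^{2i\kappa r}m^\pm(z,\kappa)$. So at a fixed point $(r,s)$, the function $\kappa\mapsto\mathbf{a}^+_\kappa$ has spectrum in $[r,\infty)$, and $\kappa\mapsto\mathbf{a}^-_\kappa$ has spectrum in $(-\infty,r]$. Let $f$ and $\tilde f$ be test functions, with the support of $f$ to the left of that of $\tilde f$. At every point one of the laws $\check{\mathbf{a}}^+(f)$, $\check{\mathbf{a}}^-(\tilde f)$ vanishes. Equation (\ref{tartar}) extends to these superpositions by Fubini's theorem, and gives $\check A^+(f)\wedge\check A^-(\tilde f)=0$.

Suppose that $\alpha<\xi_1<\xi_2<\alpha'$. There is $f$ supported to the left of $\xi_1$ with $\check A^+(f)\ne0$, and there is $\tilde f$ supported to the right of $\xi_2$ with $\check A^-(\tilde f)\ne0$. These two vectors are parallel; call one of them $\theta$. Then
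$$\spec(\theta\wedge A^-)\subset(-\infty,\xi_1],\qquad\spec(\theta\wedge A^+)\subset[\xi_2,\infty).$$
By (\ref{scatter}),
$$\frac1\tau\,\theta\wedge A^--\theta\wedge A^+=\frac\rho\tau\,\theta\wedge B^+ .$$
By property 1, the first term still has spectrum in $(-\infty,\xi_1]$. By property 2, the transform of the right-hand side is real analytic. It vanishes on $(\xi_1,\xi_2)$, hence identically. The two terms on the left have disjoint spectra, so both vanish. Therefore $A^+$ and $B^+$ are parallel to $\theta$ wherever $\rho\ne0$, and there $\av{e^{2i\kappa p}}=0$ by (\ref{dets}). This contradicts property 3, since $\av{e^{2i\kappa p}}\to1$ as $\kappa\to0$. So (\ref{order}) holds, and both numbers are finite.

The reflection $p\mapsto-p$ preserves the hypotheses. Up to signs of components, it replaces $A^\pm(\kappa)$ with $B^\pm(-\kappa)$. Let $\gamma'\le\gamma$ be the numbers (\ref{order}) for the reflected measure, so that $\spec B^+\subset(-\infty,-\gamma]$. By (\ref{dets}) and property 1, the spectrum of $\kappa^{2N}\av{e^{2i\kappa p}}$ lies in $(-\infty,\alpha'-\gamma]$. Thus, on the complementary half-line, the distribution of $p$ is a finite measure with a polynomial density, and it vanishes there. Hence $p\le\alpha'-\gamma$ almost surely. By reflection, $-p\le\gamma'-\alpha$. The sum of these two bounds is not positive, so $p$ is constant almost surely.

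It remains to treat $u$. The harmonic laws are $e^{i\kappa p}\big(f(u),f'(u)/(i\kappa)\big)$ with $f''=-\kappa^2\sigma'f$. Since $p$ is constant, (\ref{tartar}) with $\tilde\e=(u,p)$ gives $\av{(u-\bar u)f'(u)}=0$, where $\bar u=\av u$. Choose $f(\bar u)=1$ and $f'(\bar u)=0$. As $u$ moves away from $\bar u$, the quantity $f^2+f'^2/(\kappa c)^2$ can increase only where $c$ decreases, and then no faster than $c^{-2}$. This happens on a bounded set, so $f$ is bounded uniformly in $\kappa$. Since $-f'/\kappa^2=\int_{\bar u}^u\sigma'f$ and $f\to1$ as $\kappa\to0$, dominated convergence gives
$$\av{(u-\bar u)(\sigma(u)-\sigma(\bar u))}=0 .$$
As $\sigma$ is strictly increasing, $u=\bar u$ almost surely. \epf

We can now pass to the limit in the viscous system
\beq\label{visc}
u_t=p_x+\epsilon u_{xx},\qquad p_t=\sigma(u)_x+\epsilon p_{xx}.
\eeq

\begin{thm}\label{poly}
Let $\sigma$ be a polynomial of degree $d\geq3$ with $\sigma'>0$, and let $u_0\in L^{d+1}(\R/\mathbb{Z})$ and $p_0\in L^2(\R/\mathbb{Z})$. Let $(u^\epsilon,p^\epsilon)$ solve (\ref{visc}) with smooth data converging to $(u_0,p_0)$ in these spaces. These solutions exist for all $t\geq0$. Along a sequence $\epsilon\to0$ they converge, almost everywhere and in $L^1_{\rm loc}$, to a global weak solution of (\ref{string}) with data $(u_0,p_0)$. For almost every $t$, its energy $\int(p^2/2+\Sigma(u))\,dx$ does not exceed the initial one.
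\end{thm}

\pf Smooth solutions of (\ref{visc}) satisfy
\beq\label{energy}
\frac d{dt}\int\Big(\frac{p^2}2+\Sigma(u)\Big)dx=-\epsilon\int(p_x^2+c^2u_x^2)\,dx .
\eeq
The derivative of the heat kernel has $L^2$ norm $O(t^{-3/4})$ for small $t$. So, for fixed $\epsilon$, Duhamel's formula and the $L^2$ bound on $p$ show that $u$ is bounded on finite time intervals. Then so is $p$, and the solution is global.

For a harmonic law, $|\eta|\le Cc^{-1/2}$ and $|q|\le Cc^{1/2}$. Moreover $\eta_p=i\kappa\eta$, $\eta_u=i\kappa q$ and $\eta_{uu}=-\kappa^2c^2\eta$, and $c$ is bounded below. Consider the identity
$$\eta_t-q_x=\epsilon\eta_{xx}-\epsilon(\eta_{uu}u_x^2+2\eta_{up}u_xp_x+\eta_{pp}p_x^2).$$
By (\ref{energy}), the first term on the right tends to zero in $H^{-1}_{\rm loc}$ and the second is bounded in $L^1_{\rm loc}$. The left-hand side is bounded in $W^{-1,4}_{\rm loc}$, because $|q|^4\le C(1+\Sigma)$. Murat's lemma \cite{mu} states that a sequence with these three properties is precompact in $H^{-1}_{\rm loc}$. Also $u_t-p_x=\epsilon u_{xx}$ tends to zero in $H^{-1}_{\rm loc}$.

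Pass to a sequence generating Young measures $\mu_{x,t}$. They are probability measures of finite energy for almost all $(x,t)$. All the functions which enter (\ref{tartar}) in Proposition \ref{dirac-mass} grow more slowly than the energy, so their weak limits are the averages against $\mu_{x,t}$. The div-curl lemma gives (\ref{tartar}) almost everywhere for a countable dense set of frequencies. By (\ref{mbound}) and dominated convergence, it then holds for all of them.

By Proposition \ref{dirac-mass}, almost every $\mu_{x,t}$ is a point mass, so a subsequence converges almost everywhere. The functions $u^\epsilon$, $p^\epsilon$ and $\sigma(u^\epsilon)$ are uniformly integrable on bounded sets. We may therefore pass to the limit in the weak form of (\ref{visc}), initial data included. The energy bound follows from (\ref{energy}) and Fatou's lemma. \epf

\end{document}
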